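# Schurification, Witt vectors, and Hilbert schemes of K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the Hochschild homology of the Schur algebras of wreath products in characteristic $p$. The answer is a Fock space built from Witt vectors, and for a smooth variety it is governed by de Rham–Witt cohomology. We use it to decide when the Hilbert scheme of $n$ points on a K3 surface has the same Hodge numbers as in characteristic zero. This happens, and the Hodge–de Rham spectral sequence degenerates, exactly when the surface has finite height, or is supersingular of Artin invariant $\sigma$ with $n<p^\sigma$. In particular, Hodge–de Rham degeneration fails for liftable varieties as simple as the Hilbert cube of the Fermat quartic in characteristic $3$.

## 1. Introduction

### 1.1. Background

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $W=W(k)$. Lai and Minets [LM] attach Schur algebras to polynomial quantum wreath products, and show that in small characteristic Schur duality calls for their divided power forms. For the ordinary wreath product $A\wr\mathfrak S_d$, their wreath Schur algebra is the generalized Schur algebra (see [EK])
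$$\mathbf S_d(A)=\operatorname{End}_{A\wr\mathfrak S_d}\big((A^N)^{\otimes d}\big)=\Gamma^d(M_N(A)),\qquad N\ge d .$$
This makes sense for any algebra $A$. It also globalizes: a variety $S$ gives a sheaf of algebras $\mathbf S_d(S)$ on its symmetric power $S^{(d)}$. For $d<p$ these algebras are Morita equivalent to the wreath products. We ask what the divided powers contribute when $d\ge p$, and what geometry they describe.

In characteristic zero, the total Hochschild homology of the algebras $A\wr\mathfrak S_d$ is the Fock space on $HH_*(A)$ [BFK, No, ABL]. Its geometric counterpart is the formula of Göttsche and Soergel [GS] for the Hodge numbers of the Hilbert schemes $S^{[n]}$ of a surface. For a K3 surface it reads
$$\sum_{n,i,j}h^{i,j}(S^{[n]})\,x^iy^jt^n=\prod_{m\ge1}\prod_{i,j}\big(1-x^{i+m-1}y^{j+m-1}t^m\big)^{-h^{i,j}(S)}.\tag{1.1}$$

In characteristic $p$, formula (1.1) is known for $n<p$, together with Hodge–de Rham degeneration and torsion-freeness of crystalline cohomology; see Zou [Zo, Proposition A.3]. For ordinary $S$ and odd $p$, degeneration for all $n$ follows from Frobenius splitting [KT, Pe2]. We know of no other results on (1.1) or on degeneration for K3 surfaces with $n\ge p$. For Enriques surfaces in characteristic $2$, see [Sr]. In this paper we settle both questions for all K3 surfaces, all $n$ and all $p$.

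### 1.2. An overview

Call a complex *even* if its cohomology vanishes in odd degrees. For a K3 surface $S$, let $\sigma(S)\in\{1,\dots,10\}$ be its Artin invariant if $S$ is supersingular, and put $\sigma(S)=\infty$ if $S$ has finite height.

**Main results.**

**(A)** [Theorems 3.2, 3.4] *For any algebra $A$, the complex $\bigoplus_dHH(\mathbf S_d(A))$ underlies a simplicial Hopf algebra. The Dieudonné modules of its homotopy objects are given by Kaledin's Hochschild–Witt homology of $A$.*

**(B)** [Theorem 4.2] *For a smooth quasi-projective variety $S$, the complex $\bigoplus_dHH(\mathbf S_d(S))$ has a filtration whose associated graded is a derived Fock space on the groups $H^q(S,W_j\Omega^i)$.*

**(C)** [Proposition 5.1, Theorem 5.2] *The Hodge Chern classes of a correspondence that factors through $S$ are polynomials in classes that factor through the complexes $HH(\mathbf S_d(S))$.*

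**(D)** [Theorem 7.1] *For a K3 surface $S$ and $n\ge1$, the following are equivalent:*

1. *$n<p^{\sigma(S)}$;*
2. *$HH(\mathbf S_d(S))$ is even for all $d\le n$;*
3. *the Hodge numbers of $S^{[n]}$ are given by (1.1);*
4. *the Hodge–de Rham spectral sequence of $S^{[n]}$ degenerates at $E_1$.*

*When these conditions hold, $H^*_{\rm crys}(S^{[n]}/W)$ is torsion-free.*

The threshold in (D) comes from (B). The algebra $\mathbf S_d(S)$ sees Witt vectors of length $j$ when $p^{j-1}\le d$, and the de Rham–Witt cohomology of $S$ is even for $j\le\sigma(S)$.

Part (A) uses Kaledin's trace functors [Ka1, Ka2]; characteristic polynomials with values in such Witt vectors also appear in [DKNP]. Dieudonné theory was applied to simplicial Hopf algebras in [GT]. Part (C) lets us use Markman's method of decomposing the diagonal [Ma1, Ma2], see also [To]. Over $\mathbb C$ that method rests on the Künneth formula in topological K-theory, and here the Schur algebra takes its place.

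The failure for $n\ge p^{\sigma}$ is proved directly, and for $\sigma=1$ the reason is short. The generator $u$ of $H^2(S^{[p]},\mathcal O)$ satisfies $u^p\ne0$. Frobenius sends $u$ to the de Rham class of a $2$-form, and the $p$-th power of any $2$-form is zero. Hence the conjugate spectral sequence kills $u^p$.

We treat undeformed wreath products only, and we do not compute the Hodge numbers of $S^{[n]}$ in the range where they jump.

### 1.3. Applications

*The question of Deligne and Illusie.* It was asked in [DI] whether liftability forces the de Rham complex to decompose in every dimension. Petrov [Pe1] answered this negatively. He used multiplicative structures, Steenrod operations and the cohomology of groups of Lie type, and his examples approximate the classifying stack of a non-commutative finite group scheme. Part (D) gives counterexamples in every characteristic which are good reductions of hyperkähler varieties.

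*Symplectic varieties in small characteristic.* For K3 surfaces of finite height, (D) removes every restriction on $p$. The same holds for liftable fine moduli spaces of stable sheaves on them (Corollary 7.3).

### 1.4. Organization

Section 2 collects the tools. Sections 3, 4 and 5 prove (A), (B) and (C). Section 6 treats supersingular surfaces, and Section 7 assembles (D) and gives examples. Appendix A computes the cohomology of the structure sheaf of $S^{[n]}$.

## 2. Prerequisites

### 2.1. Generalized Schur algebras

We write $\Gamma^d(M)=(M^{\otimes d})^{\mathfrak S_d}$. Since $k$ is infinite, it is spanned by the tensors $x^{\otimes d}$. For a vector space $M$, the space $\mathbf S_d(M)=\Gamma^d(M_N(k)\otimes M)$ is a bimodule over the classical Schur algebra $\mathbf S_d=\mathbf S_d(k)$. We always assume $N\ge d$.

**Lemma 2.1.** *Let $P$ be a right $A$-module and $Q$ a projective left $A$-module. View $P^N$ as rows and $Q^N$ as columns. Then $\Gamma^d(Q^N)$ is a projective $\mathbf S_d(A)$-module, and matrix multiplication induces*
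$$\Gamma^d(P^N)\otimes_{\mathbf S_d(A)}\Gamma^d(Q^N)\cong\Gamma^d(P\otimes_AQ).$$

*Proof.* We may assume $Q$ is free. Then $\Gamma^d(Q^N)=\bigoplus_\lambda\bigotimes_i\Gamma^{\lambda_i}(A^N)$, summed over weak compositions $\lambda$ of $d$ indexed by a basis of $Q$. Each $\lambda$ has at most $N$ nonzero parts, so its summand is isomorphic to $\mathbf S_d(A)1_\lambda$ for a weight idempotent $1_\lambda$. Finally, $\Gamma^d(P^N)1_\lambda=\bigotimes_i\Gamma^{\lambda_i}(P)$. ∎

The proof also works for flat modules over any commutative base ring. The lemma shows that $\mathbf S_d(M)$ is projective on either side, and that
$$\mathbf S_d(M)\otimes_{\mathbf S_d}\mathbf S_d(M')\cong\mathbf S_d(M\otimes M').\tag{2.1}$$

For a quasi-projective variety $S$, the sheaf $\mathbf S_d(S)$ has sections $\mathbf S_d(\mathcal O(U))$ over $U^{(d)}$, for $U\subset S$ affine open. By $HH(\mathbf S_d(S))$ we mean the Hochschild complex of its category of perfect modules.

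### 2.2. Polynomial functors and Čech complexes

A polynomial functor $T$ from an additive category to vector spaces extends to a homotopy invariant functor $LT$ on bounded complexes [BGMN, §2], see also [Il1, I.4]. If $K$ is a cosimplicial simplicial object whose normalized double complex is bounded, with total complex $C$, then $LT(C)$ is the totalization of $T(K)$. We shall use the décalage isomorphisms
$$L\mathrm{Sym}^d(V[2])\simeq\Gamma^d(V)[2d],\qquad L\Gamma^d(V[-2])\simeq\mathrm{Sym}^d(V)[-2d].\tag{2.2}$$

A *$d$-cover* of $S$ is a finite affine open cover $\{U_\alpha\}$ such that any $d$ points lie in a common member. Equivalently, the $U_\alpha^{(d)}$ cover $S^{(d)}$. Order the indices. For a nonempty set $\beta$ of indices, let $U_\beta$ be the corresponding intersection. Put
$$\check C_q=\coprod_{\alpha_0\le\dots\le\alpha_q}U_{\alpha_0}\cap\dots\cap U_{\alpha_q}.$$

Let $T$ be a presheaf of complexes on finite disjoint unions $U$ of affine open subsets of $S$. We say that $T$ has *$d$-descent* if $T(U)\simeq\operatorname{holim}_\beta T(U_\beta)$ for every $d$-cover of every such $U$. By Zariski descent on $U^{(d)}$, this holds for $U\mapsto HH(\mathbf S_d(\mathcal O(U)))$, and for $U\mapsto\Gamma^d(E(U))$ with $E$ a vector bundle.

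**Lemma 2.2.** *If $T$ has $d$-descent and $\{U_\alpha\}$ is a $d$-cover of $S$, then $\operatorname{holim}_\beta T(U_\beta)\simeq\operatorname{Tot}T(\check C_\bullet)$.*

*Proof.* We compute the homotopy limit of $T(\check C_q\times_SU_\beta)$ in two orders. For fixed $q$, the limit over $\beta$ is $T(\check C_q)$ by $d$-descent.

For fixed $\beta$, choose $\alpha_*\in\beta$. The monotone map $\alpha\mapsto\max(\alpha,\alpha_*)$ induces an endomorphism of $\check C_\bullet\times_SU_\beta$. It is simplicially homotopic both to the identity and to the map induced by $\alpha\mapsto\alpha_*$. Hence $\check C_\bullet\times_SU_\beta\to U_\beta$ is a simplicial homotopy equivalence, and the limit over $q$ is $T(U_\beta)$. ∎

### 2.3. Hopf algebras

Let $\mathcal H$ be the category of commutative and cocommutative Hopf algebras $H=\bigoplus_{d\ge0}H_d$ with $H_0=k$. We call $d$ the *weight*; it introduces no signs. The category $\mathcal H$ is abelian, with direct sum $\otimes$, and every object is free over each of its Hopf subalgebras [MM, Sc].

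Let $D_n(H)$ be the set of sums $1+h_1+\dots+h_n$ with $h_i\in H_i$ and $\Delta h_i=\sum_ah_a\otimes h_{i-a}$. It is a group under multiplication modulo weights $>n$. The functor $D_n$ is corepresented by the Hopf algebra $k[h_1,\dots,h_n]$ of truncated big Witt vectors. This is a tensor product of $p$-typical Witt Hopf algebras, which are the projective generators in Schoeller's Dieudonné theory [Sc]. Therefore **$D_n$ is exact**.

If $m$ is the lowest positive weight with $H_m\neq0$, then $D_m(H)=H_m$. So if $D_m(H)=0$ for all $m\le n$, then $H$ is trivial in weights $\le n$.

### 2.4. Polynomial Witt vectors

For a vector space $M$ with a free $W$-lift $\widetilde M$, Kaledin [Ka1] defines
$$W_j(M)=\hat H^0\big(\mathbb Z/p^j,\widetilde M^{\otimes p^j}\big),$$
the invariants modulo norms. This is functorial in $M$. There are restriction maps $R\colon W_{j+1}\to W_j$, which commute with the Teichmüller and Verschiebung maps.

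Rotation of tensor factors gives $W_j(M\otimes M')\cong W_j(M'\otimes M)$. For an algebra $A$, this makes $W_j(A^\natural)\colon[q]\mapsto W_j(A^{\otimes(q+1)})$ a cyclic abelian group. Its homotopy groups are denoted $W_jHH_i(A)$. For $A$ commutative and smooth of finite type, [Ka2, §6] gives natural isomorphisms
$$W_jHH_i(A)\cong W_j\Omega^i_A\tag{2.3}$$
compatible with $R$. The map $R\colon W_{j+1}\Omega_A^i\to W_j\Omega_A^i$ is surjective, and its kernel is the kernel of multiplication by $p$ [Il2, I.3.4].

### 2.5. K3 surfaces

Let $S$ be a K3 surface. If $S$ is supersingular, then $NS(S)$ has rank $22$ by the Tate conjecture [MP, KMP], and its discriminant group is $(\mathbb Z/p)^{2\sigma(S)}$ [Ar], [Il2, II.7.2].

**Lemma 2.3.** *We have $H^1(S,W_j\mathcal O)=H^1(S,W_j\Omega^2)=0$ for all $j$, and $H^0(S,W_j\Omega^1)=H^2(S,W_j\Omega^1)=0$ for $j\le\sigma(S)$.*

*Proof.* The groups $H^q(W_j\Omega^i)$ and $H^{2-q}(W_j\Omega^{2-i})$ are dual [Ek], so it suffices to treat $H^1(W_j\mathcal O)$ and $H^2(W_j\Omega^1)$. The first vanishes because $H^1(\mathcal O)=0$. The second is a quotient of $H^2(W\Omega^1)/dV^jH^2(W\mathcal O)$.

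We use [Il2, II.7.2]. In finite height, $H^2(W\Omega^1)=0$. In the supersingular case, $H^2(W\mathcal O)=k[[x]]$ with $Vx^i=x^{i+1}$, and $d\colon H^2(W\mathcal O)\to H^2(W\Omega^1)$ is surjective with kernel spanned by $1,\dots,x^{\sigma-1}$. Thus $dV^j$ is surjective for $j\le\sigma$. ∎

By [De], $S$ lifts to a projective K3 surface $\mathcal S$ over a discrete valuation ring $\mathfrak o$ finite over $W$. The relative Hilbert scheme $\mathcal S^{[n]}$ is smooth and projective.

**Lemma 2.4.** *Let $\mathcal S$ be a smooth quasi-projective surface over $\mathfrak o$ with a nowhere vanishing $2$-form $\omega$. Then $\omega_1\wedge\dots\wedge\omega_n$ descends to a nowhere vanishing top form $\mathrm{vol}$ on $\mathcal S^{[n]}$.*

*Proof.* Over the locus of distinct points this is étale descent, and on the generic fibre it is Beauville's theorem [Be]. These two open sets contain all points of codimension one of the regular scheme $\mathcal S^{[n]}$. ∎

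## 3. Hochschild homology of Schur algebras

### 3.1. The cocenter functor

Put $F_d(M)=HH_0(\mathbf S_d,\mathbf S_d(M))$. Once a basis of $M$ is chosen, an element $x\in M_N(k)\otimes M$ is a tuple of matrices, and each word $w$ in the basis gives a matrix $w(x)$. Let $e_i(w)$ be the $i$-th coefficient of the characteristic polynomial of $w(x)$. It is a function of $x$ of degree $i|w|$. A *Lyndon word* is the standard representative of a cyclic word which is not a proper power.

**Proposition 3.1.**

(a) *$HH_i(\mathbf S_d,\mathbf S_d(M))=0$ for $i>0$.*

(b) *For finite-dimensional $M$, the dual $F_d(M)^*$ is the degree $d$ part of the polynomial ring on the $e_i(w)$, where $i\ge1$ and $w$ is a Lyndon word.*

*Proof.* (a) We may assume $\dim M=r<\infty$. The dual of the group in question is $\operatorname{Ext}^i_{\mathbf S_d^e}(\mathbf S_d,k[M_N^{\oplus r}]_d)$, which can be computed over $GL_N\times GL_N$. By the Cauchy filtration, $\mathbf S_d$ has a Weyl filtration and $k[M_N]$ has a good filtration. Good filtrations are preserved by tensor products, so the group vanishes [Ja, II.4].

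(b) The dual consists of the polynomials $f$ of degree $d$ with $f(gx)=f(xg)$ for all $g\in M_N(k)$. These are the conjugation invariants, and by [Do] they are spanned by monomials in the $e_i(w)$.

In characteristic zero and for $d\le N$, the monomials in the traces $\operatorname{tr}(w^i)$ form a basis of the invariants [Pro]. The two sets of monomials have the same size, and the dimension of invariants cannot drop in characteristic $p$. Hence our spanning set is a basis. ∎

In particular $F_d(M)$ does not depend on $N$. Multiplication of invariants and block sum of matrices make $F(M)=\bigoplus_dF_d(M)$ an object of $\mathcal H$. For infinite-dimensional $M$ we pass to filtered colimits.

A square matrix $x$ with entries in $M$ defines the group-like series $\gamma(x)=\sum_d[x^{\otimes d}]$, and $\gamma(x\oplus y)=\gamma(x)\gamma(y)$. Cyclic invariance of $HH_0$ and (2.1) give
$$\tau\colon F(M\otimes M')\xrightarrow{\ \sim\ }F(M'\otimes M),\qquad\gamma(xy)\mapsto\gamma(yx).$$
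The components of the series $\gamma(xy)$ span, and the formula respects block sums, so $\tau$ is a map of Hopf algebras.

For an algebra $A$ we obtain a simplicial object $F(A^\natural)\colon[q]\mapsto F(A^{\otimes(q+1)})$ of $\mathcal H$. Its faces multiply adjacent factors, and the last face applies $\tau$ first.

**Theorem 3.2.** *There is a quasi-isomorphism $HH(\mathbf S_d(A))\simeq F_d(A^\natural)$, natural in $A$.*

*Proof.* Let $\mathbf A=\mathbf S_d(A)$, and let $\mathbf A^{(q)}=\mathbf S_d(A^{\otimes q})$ be its $q$-th tensor power over $\mathbf S_d$. The relative bar complex, with terms $\mathbf A^e\otimes_{\mathbf S_d^e}\mathbf A^{(q)}$, resolves the bimodule $\mathbf A$. Since $\mathbf A$ is projective over $\mathbf S_d$ on both sides,
$$\operatorname{Tor}_i^{\mathbf A^e}\big(\mathbf A,\mathbf A^e\otimes_{\mathbf S_d^e}\mathbf A^{(q)}\big)=HH_i\big(\mathbf S_d,\mathbf A^{(q+1)}\big).$$
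This vanishes for $i>0$ by Proposition 3.1(a). Hence the natural map from the cyclic bar complex of $\mathbf A$ to the relative cyclic bar complex is a quasi-isomorphism. The latter is $F_d(A^\natural)$. ∎

### 3.2. Witt vectors

**Proposition 3.3.** *There is a natural isomorphism of groups*
$$D_n(F(M))\cong\prod_{n<\ell\le pn,\ p\mid\ell}\hat H^0\big(\mathbb Z/\ell,\widetilde M^{\otimes\ell}\big),\qquad\gamma(x)\mapsto(\operatorname{tr}\tilde x^{\ell})_\ell,$$
*where $\tilde x$ is any lift of $x$. It takes $\tau$ to the rotation of tensor factors.*

*Proof.* Assume that $M$ is finite-dimensional and choose a basis of $\widetilde M$. Write $\mathbb W_s(k)=(1+tk[t])/(t^{s+1})$. By Proposition 3.1(b),
$$D_n(F(M))=\prod_{w\text{ Lyndon}}\mathbb W_{\lfloor n/|w|\rfloor}(k),\qquad\gamma(x)\mapsto\big(\det(1-tw(x))\big)_w .$$
The orbit sums of the words $w^r$ give
$$\hat H^0\big(\mathbb Z/\ell,\widetilde M^{\otimes\ell}\big)=\bigoplus_{r|w|=\ell}W/rW .$$
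The $w$-coordinate of $\operatorname{tr}\tilde x^\ell$ is $\operatorname{tr}w(\tilde x)^r$, which is the $r$-th ghost component of $\det(1-tw(\tilde x))$.

The ghost components of a lift define an isomorphism
$$\mathbb W_s(k)\cong\prod_{s<r\le ps,\ p\mid r}W/rW.$$
Indeed, this is the $p$-typical decomposition, followed on each factor by the isomorphism $W_e(k)\to W/p^e$, $(a_i)\mapsto\sum_ip^i\tilde a_i^{p^{e-i}}$. The product over $w$ is an isomorphism with the stated effect on $\gamma(x)$.

Let $x$ be the cyclic matrix of size $i|w|$ whose nonzero entries spell $w^i$, with one entry scaled by $\lambda$. Its $w$-coordinate is $1-\lambda t^i$, and its other coordinates are $1$. So the elements $\gamma(x)$ generate $D_n(F(M))$. On these generators, naturality and compatibility with $\tau$ are clear. ∎

For $m\le n$ prime to $p$, let $j(m,n)$ be the least $j$ with $mp^j>n$. We write
$$\mathbb W_n\Omega^i=\prod_{m\le n,\ p\nmid m}W_{j(m,n)}\Omega^i .$$

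**Theorem 3.4.** *Let $\pi_iF(A^\natural)$ denote homotopy taken in the abelian category $\mathcal H$. There are natural isomorphisms*
$$D_n\big(\pi_iF(A^\natural)\big)\cong\prod_{m\le n,\ p\nmid m}W_{j(m,n)}HH_i(A),$$
*which take the truncations $D_{n+1}\to D_n$ to the restriction maps. For $A$ commutative and smooth, the right-hand side is $\mathbb W_n\Omega^i_A$.*

*Proof.* The indices in Proposition 3.3 are the numbers $\ell=mp^j$ with $j=j(m,n)$, and the $\ell$-th factor is $W_j(M^{\otimes m})^{\mathbb Z/m}$. Hence the corresponding factor of $D_n(F(A^\natural))$ consists of the $\mathbb Z/m$-invariants of the $m$-fold edgewise subdivision of $W_j(A^\natural)$.

Subdivision preserves homotopy groups, and $\mathbb Z/m$ acts trivially on them [Ka2, §1]. Taking invariants is exact because $p\nmid m$. Since $D_n$ is exact, we obtain the isomorphism.

In the coordinates of the previous proof, $R$ is the usual restriction of Witt vectors, because it commutes with the Teichmüller and Verschiebung maps. Thus $R(\operatorname{tr}\tilde y^{p^{j+1}})=\operatorname{tr}\tilde y^{p^j}$. Taking $y=x^m$ gives the compatibility with truncation. The last claim is (2.3). ∎

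## 4. Schur algebras of varieties

### 4.1. Derived Fock spaces

The functor $H\mapsto H_d$ on $\mathcal H$ is polynomial of degree $\le d$. Let $\mathrm{Fock}_d$ be its extension to bounded complexes, and let $\mathrm{Fock}=\bigoplus_d\mathrm{Fock}_d$. It takes direct sums to tensor products. We have $\mathrm{Fock}(H)=H$, while $\mathrm{Fock}(H[r])$ is an iterated bar construction for $r>0$ and an iterated cobar construction for $r<0$.

**Lemma 4.1.** *Let $K$ be a cosimplicial simplicial object of $\mathcal H$. Assume that the cosimplicial objects $\pi_iK$ have bounded normalized complexes and vanish for $i\gg0$. Then $\operatorname{Tot}K$ has a filtration, finite in each weight, with associated graded*
$$\bigotimes_{q,i}\mathrm{Fock}\big(H^q(\pi_iK)[i-q]\big).$$

*Proof.* Given a short exact sequence $H'\to H\to H''$, filter $H$ by the ideals $H'_{\ge a}H$. Since $H$ is free over $H'$, the associated graded is $H'\otimes H''$, naturally in the sequence. By iteration, any finite filtration of $K$ in $\mathcal H$ yields a filtration of $\operatorname{Tot}K$, finite in each weight, whose associated graded is the totalization of the tensor product of the subquotients.

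An acyclic simplicial object $L$ of $\mathcal H$ has underlying complex quasi-isomorphic to $k$. Indeed, $L$ agrees with $L/\tau_{\ge r}L$ in simplicial degrees $<r$, and this quotient has a finite filtration by contractible objects.

Now use canonical truncations in the simplicial direction. They give a finite filtration of $K$ whose subquotients are the objects $(\pi_iK)[i]$ and simplicially acyclic objects. The latter can be dropped from the tensor product. Next truncate each bounded complex $\pi_iK$ in the cosimplicial direction. The subquotients are now the objects $H^q(\pi_iK)$ placed in bidegree $(q,i)$, together with bounded contractible complexes. We conclude by §2.2. ∎

**Theorem 4.2.** *Let $S$ be a smooth quasi-projective variety, and fix $n$. There are Hopf algebras $H^{q,i}\in\mathcal H$ with*
$$D_m(H^{q,i})\cong H^q(S,\mathbb W_m\Omega^i)\quad\text{for all }m,$$
*compatibly with restriction, such that for $d\le n$ the complex $HH(\mathbf S_d(S))$ has a finite filtration whose associated graded is the weight $d$ part of*
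$$\bigotimes_{q,i}\mathrm{Fock}\big(H^{q,i}[i-q]\big).$$

*Proof.* Choose an $n$-cover of $S$. Put $K=F(\mathcal O(\check C_\bullet)^\natural)$ and $H^{q,i}=H^q(\pi_iK)$. By Lemma 2.2 and Theorem 3.2, the weight $d$ part of $\operatorname{Tot}K$ is $HH(\mathbf S_d(S))$.

By Theorem 3.4, $D_m(\pi_iK)$ is the Čech object of $\mathbb W_m\Omega^i$, a sheaf with no higher cohomology on affines. Since the functors $D_m$ are exact and jointly detect nonzero objects, this identifies $D_m(H^{q,i})$ and verifies the hypotheses of Lemma 4.1. ∎

### 4.2. Evenness

**Lemma 4.3.** *Let $H\in\mathcal H$.*

(a) *If the ring $H$ is reduced, then $\mathrm{Fock}(H[2])$ is even.*

(b) *If all maps $D_{m+1}(H)\to D_m(H)$ are surjective, then $\mathrm{Fock}(H[-2])$ is even.*

*Proof.* (a) By passing to a filtered colimit, we may assume $H$ is finitely generated. Borel's theorem [MM, §7] then gives $H\cong\mathrm{Sym}(V)$ as an augmented algebra. The structure maps of the simplicial object attached to $H[2]$ use only the product, unit and counit. Hence $\mathrm{Fock}(H[2])\simeq L\mathrm{Sym}(V[2])$, which is even by (2.2).

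(b) Let $m$ be the lowest positive weight with $V=H_m\ne0$. Since $\Gamma(V)$ is the cofree connected cocommutative coalgebra, the projection $H\to V$ extends to a coalgebra map $H\to\Gamma(V)$. This is a Hopf algebra map, because the projection kills products of elements of positive weight.

For $r\ge m$ we have $D_r(\Gamma(V))=V=D_m(H)$, and the induced map on $D_r$ is the truncation. So $H\to\Gamma(V)$ is an epimorphism. Its kernel $H'$ has $D_r(H')=\ker(D_r(H)\to D_m(H))$. Thus $H'$ again satisfies the hypothesis, and is trivial in weights $\le m$.

Iterating, we see that in any given weight $\mathrm{Fock}(H[-2])$ has a finite filtration whose graded pieces come from tensor products of complexes $L\Gamma(V[-2])$. These are even by (2.2). ∎

**Corollary 4.4.** *If $S$ is a K3 surface and $n<p^{\sigma(S)}$, then $HH(\mathbf S_d(S))$ is even for all $d\le n$.*

*Proof.* We examine the factors in Theorem 4.2. Those with $q=i$ lie in degree zero.

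For $m\le n$, the sheaf $\mathbb W_m\Omega^i$ involves only lengths $j$ with $p^{j-1}\le n$, hence only $j\le\sigma(S)$. By Lemma 2.3, the $H^{q,i}$ with $q+i$ odd are trivial in weights $\le n$.

The restriction maps on $H^2(S,\mathbb W_m\mathcal O)$ are surjective because $\dim S=2$. So Lemma 4.3(b) applies to $H^{2,0}$.

It remains to show that $H^{0,2}$ is reduced. It is a Hopf subalgebra of $H=\pi_2F(A^\natural)$, where $A=\mathcal O(\check C_0)$. Suppose $x\in H_m$ is a nonzero element of lowest weight with $x^p=0$. Frobenius is injective in lower weights, so $x$ is primitive and $1+x\in D_m(H)$. Lift this element to $h\in D_{pm}(H)=\mathbb W_{pm}\Omega_A^2$. Then $h^p=1+x^p=1$, that is, $h$ is $p$-torsion. By §2.4, $h$ restricts to zero in $\mathbb W_m\Omega^2_A$. Hence $x=0$, a contradiction. ∎

## 5. Chern classes via Schur algebras

In this section $S$, $X$, $Y$ are smooth projective varieties, and $\pi\colon X\times S\times Y\to X\times Y$ is the projection.

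### 5.1. Atiyah classes as endomorphisms

Let $\mathfrak X$ be the derived scheme over $X$ with structure sheaf $L\mathrm{Sym}(\Omega^1_X[1])=\bigoplus_j\Omega_X^j[j]$, and define $\mathfrak Y$ likewise. Then
$$H^r(\mathfrak X,\mathcal O)=\bigoplus_jH^{j+r}(X,\Omega^j),\qquad H^0(\mathfrak X\times\mathfrak Y,\mathcal O)=\bigoplus_rH^r(\mathfrak X,\mathcal O)\otimes H^{-r}(\mathfrak Y,\mathcal O).$$
Call an element of the second ring *even* if its components with $r$ odd vanish. The even elements form a subring.

The Atiyah class $G\to G\otimes\Omega^1_X[1]$ of a vector bundle $G$ on $X$ is an endomorphism $\mathrm{at}_G$ of its pullback to $\mathfrak X$. A bundle with an endomorphism is a map to the stack $[\mathfrak{gl}_r/GL_r]$, so it has a characteristic polynomial. With the usual normalization of signs, the splitting principle gives
$$\det(1+t\,\mathrm{at}_G)=\sum_jc_j(G)\,t^j,\qquad c_j(G)\in H^j(X,\Omega^j).$$

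### 5.2. Factorization

Let $E$, $E'$ be vector bundles on $X\times S$ and $S\times Y$ with $R^{>0}\pi_*(E\otimes E')=0$. Then $G=\pi_*(E\otimes E')$ is a vector bundle whose formation commutes with base change. Let $a$, $a'$ be any endomorphisms of the pullbacks of $E$, $E'$ to $\mathfrak X\times S$ and $S\times\mathfrak Y$. They induce an endomorphism $a\otimes a'$ of $G$ over $\mathfrak X\times\mathfrak Y$.

**Proposition 5.1.** *There are a class $\theta\in H^0\big(R\Gamma(\mathfrak X,\mathcal O)\otimes HH(\mathbf S_d(S))\big)$ and a map of complexes $\psi\colon HH(\mathbf S_d(S))\to R\Gamma(\mathfrak Y,\mathcal O)$ such that*
$$\operatorname{tr}\big(\Gamma^d(a\otimes a')\mid\Gamma^dG\big)=(1\otimes\psi)(\theta).$$
*In particular, this trace is even if $HH(\mathbf S_d(S))$ is even.*

*Proof.* Let $B$ be a commutative $k$-algebra. A vector bundle $L$ on $S_B$ defines a sheaf $\Gamma^d(L)$ on $S^{(d)}_B$, with sections $\Gamma^d_B(L(U))$ over $U^{(d)}_B$. This construction and the isomorphism of Lemma 2.1 are natural in the bundles and commute with base change. Applied levelwise, they extend to simplicial commutative rings $B$, hence to derived base schemes.

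We thus obtain a locally projective left $\mathbf S_d(S)$-module $\mathbf E=\Gamma^d(E^N)$ over $\mathfrak X$, with endomorphism $\Gamma^d(a)$. Similarly we obtain a right module $\mathbf E'=\Gamma^d(E'^N)$ over $\mathfrak Y$, with endomorphism $\Gamma^d(a')$. Let $\rho$ denote projection along $S^{(d)}$. Restriction of sections and Lemma 2.1 give
$$\Gamma^dG\longrightarrow R\rho_*\Gamma^d(E\otimes E')\cong R\rho_*\big(\mathbf E'\otimes_{\mathbf S_d(S)}\mathbf E\big).\tag{5.1}$$
By naturality, this intertwines $\Gamma^d(a\otimes a')$ with $\Gamma^d(a')\otimes\Gamma^d(a)$.

We claim that (5.1) is an equivalence. It is pulled back from $X\times Y$, so we may check this over an affine open $\operatorname{Spec}B\subset X\times Y$. There the augmented Čech complex $G\to(E\otimes E')(\check C_\bullet)$ has as normalization a bounded exact complex of projective $B$-modules. So the augmentation is a cosimplicial homotopy equivalence, and it remains one after applying $\Gamma^d_B$. Lemma 2.2 proves the claim.

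Let $\mathcal D$ be the category of perfect $\mathbf S_d(S)$-modules. The pair $(\mathbf E,\Gamma^d(a))$ has a trace class in $HH_0(\operatorname{Perf}\mathfrak X\otimes\mathcal D)$. Let $\theta$ be its image under the Künneth isomorphism and the projection $HH(\operatorname{Perf}\mathfrak X)\to R\Gamma(\mathfrak X,\mathcal O)$.

The module $\mathbf E'$ is pulled back from a coherent sheaf flat over $Y$. Hence $P\mapsto R\rho_*(\mathbf E'\otimes_{\mathbf S_d(S)}P)$ is a functor $\Psi\colon\mathcal D\to\operatorname{Perf}\mathfrak Y$. The endomorphism $\Gamma^d(a')$ extends it to a functor on $\mathcal D\otimes\operatorname{Perf}k[z]$. Let $\psi$ be the external product with $z\in HH_0(k[z])$, followed by the map induced by this functor and by the projection to $R\Gamma(\mathfrak Y,\mathcal O)$.

Trace classes are functorial and compatible with external products. Therefore $(1\otimes\psi)(\theta)$ is the trace of $\Gamma^d(a')\otimes\Gamma^d(a)$ on the right-hand side of (5.1). ∎

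**Theorem 5.2.** *Let $\xi\in K_0(X\times S)$, $\eta\in K_0(S\times Y)$ and $m\ge1$. The class $c_m(R\pi_*(\xi\cdot\eta))$ is even under either of the following assumptions:*

(a) *$HH(\mathbf S_d(S))$ is even for $d\le m$;*

(b) *$HH(\mathbf S_d(S))$ is even for $d\le m/2$, and $R\Gamma(X,\mathcal O)$ and $R\Gamma(Y,\mathcal O)$ are even.*

*Proof.* We show that the Chern polynomial has even coefficients modulo $t^{m+1}$. Such polynomials with constant term $1$ form a group, so this statement is additive in $\xi$ and $\eta$. Since $1-[\mathcal O_S(1)]$ is nilpotent, the class of a bundle is an integer combination of its arbitrarily positive twists. We may therefore assume that $\xi=[E]$ and $\eta=[E']$ are as above.

Let $a$ and $a'$ be the components of the Atiyah classes of $E$ and $E'$ along $X$ and $Y$. The Atiyah extension of $E\otimes E'$ relative to $S$ pushes forward to that of $G$, so $\mathrm{at}_G=a\otimes1+1\otimes a'$.

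Amitsur's formula [Am] states that $\det(1-t(x+y))=\prod_w\det(1-t^{|w|}w(x,y))$, where $w$ runs over Lyndon words in two letters. It is an identity of invariant functions on pairs of matrices, so it holds over derived schemes. If $w$ contains the two letters $i(w)$ and $j(w)$ times, we obtain
$$\det(1-t\,\mathrm{at}_G)^{-1}=\prod_w\ \sum_{d\ge0}t^{d|w|}\operatorname{tr}\Gamma^d\big(a^{i(w)}\otimes a'^{\,j(w)}\big).$$

Modulo $t^{m+1}$, only $d\le m/|w|$ occurs. Proposition 5.1 settles (a), and it settles the factors with $|w|\ge2$ in (b).

The two remaining factors involve $a\otimes1$ and $1\otimes a'$. They are pulled back from $\mathfrak X\times Y$ and $X\times\mathfrak Y$. Their coefficients lie in $H^*(\mathfrak X,\mathcal O)\otimes H^*(Y,\mathcal O)$ and $H^*(X,\mathcal O)\otimes H^*(\mathfrak Y,\mathcal O)$, so they are even under (b). ∎

### 5.3. The diagonal

Let $X$ be a smooth projective moduli space of stable sheaves on a complex K3 surface, with a universal sheaf $\mathcal E$. Markman [Ma1, Theorem 1], [Ma2, Theorem 8] proved that
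$$[\Delta]=c_{\dim X}\big(-R\pi_*(\mathcal E^\vee\otimes\mathcal E)\big)\quad\text{in }CH^*(X\times X),\tag{5.2}$$
where the dual and the tensor product are derived. By specialization of Chow groups, (5.2) also holds for any good reduction of these data. In particular it holds for $S^{[n]}$ over $k$, with $\mathcal E$ the universal ideal sheaf.

**Corollary 5.3.** *Let $S$ be a K3 surface such that $HH(\mathbf S_d(S))$ is even for $d\le n$. Then $H^q(S^{[n]},\Omega^j)=0$ whenever $q+j$ is odd.*

*Proof.* Take $X=Y=S^{[n]}$. The complex $R\Gamma(X,\mathcal O)$ is even by Corollary A.2. By (5.2) and Theorem 5.2(b) with $m=2n$, the Hodge class of the diagonal is even. As a correspondence it therefore kills $H^q(X,\Omega^j)$ for $q+j$ odd. But it acts as the identity. ∎

## 6. Supersingular surfaces

Let $S$ be a K3 surface, $X=S^{[n]}$, and $Z\subset X\times S$ the universal subscheme. The formula $\mu(h)=\mathrm{pr}_{X*}([Z]\cdot\mathrm{pr}_S^*h)$ defines compatible maps on Chow groups, crystalline cohomology and de Rham cohomology. Let $\varphi$ be the crystalline Frobenius. On de Rham cohomology it factors as
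$$H^*_{\rm dR}(X)\longrightarrow H^*(X,\mathcal O)\xrightarrow{\ \iota\ }H^*_{\rm dR}(X),$$
where the ring homomorphism $\iota$ is induced by $g\mapsto g^p$.

The map $\iota$ is an edge map of the conjugate spectral sequence. By the Cartier isomorphism and a dimension count, that sequence degenerates exactly when the Hodge–de Rham sequence does. Thus **degeneration forces $\iota$ to be injective**.

### 6.1. A class with nonzero powers

Fix a nonzero $2$-form $\omega$ on $S$ and a class $y\in H^2_{\rm dR}(S)$ with $\int y\omega\ne0$. Let $u\in H^2(X,\mathcal O)$ be the image of $\mu(y)$.

**Lemma 6.1.** *We have $u^n\ne0$.*

*Proof.* Lift $S$, $\omega$, $y$ to $\mathcal S$, $\tilde\omega$, $\tilde y$ over $\mathfrak o$. Since $[Z]=-c_2(\mathcal O_Z)$, the map $\mu$ lifts to relative de Rham cohomology. On the generic fibre, $\mu(\tilde y)$ and $\mathrm{vol}$ come from the symmetric classes $\sum_i\tilde y_i$ and $\prod_i\tilde\omega_i$ on $\mathcal S^n$. Hence
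$$\int_{\mathcal S^{[n]}}\mu(\tilde y)^n\,\mathrm{vol}=\frac1{n!}\int_{\mathcal S^n}\Big(\sum_i\tilde y_i\Big)^n\prod_i\tilde\omega_i=\Big(\int_{\mathcal S}\tilde y\,\tilde\omega\Big)^n\in\mathfrak o^\times .$$
By Lemma 2.4 we can reduce this to $k$, so $\mu(y)^n\,\mathrm{vol}\ne0$. The class of $\mathrm{vol}$ annihilates the first step $F^1$ of the Hodge filtration. Therefore $\mu(y)^n\notin F^1$, which means $u^n\neq0$. ∎

**Lemma 6.2.** *The map $\mu\colon H^2_{\rm crys}(S/W)\to H^2_{\rm crys}(X/W)$ commutes with $\varphi$.*

*Proof.* Frobenius multiplies both $[Z]$ and the class of a point of $S$ by $p^2$. This gives $p^2\mu\varphi=p^2\varphi\mu$. So it suffices to show that $H^2_{\rm crys}(X/W)$ is torsion-free, and by universal coefficients this follows from $H^1_{\rm dR}(X)=0$.

We have $H^1(X,\mathcal O)=0$ by Corollary A.2. A $1$-form on $X$ pulls back to the complement of the diagonals in $S^n$, and extends across them since they have codimension two. As $H^0(S^n,\Omega^1)=0$, it vanishes. ∎

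### 6.2. Linearizing $p$-th powers

The $p$-th power map on cohomology is Frobenius-semilinear. On the classes of interest, it also agrees with a linear map.

**Lemma 6.3.** *For each $j\ge0$ there is a $k$-linear map $Q_j\colon H^2_{\rm dR}(S)\to H^{2p^j}_{\rm dR}(X)$ such that $Q_j(t)=\mu(t)^{p^j}$ for every divisor class $t$.*

*Proof.* We use Primozic's Steenrod operations on $CH^*/p$ in characteristic $p$ [Pri]. The total operation $P=\sum_iP^i$ is a ring homomorphism commuting with pullback. It satisfies $P^m(x)=x^p$ in codimension $m$, and $P(t)=t+t^p$ for a divisor class. By [Pri, §7], there is a characteristic class $w$ such that
$$P(\mathrm{pr}_{X*}\alpha)=\mathrm{pr}_{X*}\big(P(\alpha)\,w(-T_S)\big).$$

For a divisor class $t$ on $S$ we have $t^p=0$ in $CH^*(S)/p$. For $p>2$ this holds by dimension. For $p=2$, the zero-cycle $t^2$ has even degree, and zero-cycles of degree zero form a divisible group.

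Suppose that $\mu(t)^m=\mathrm{pr}_{X*}(t\cdot Z_j)$ for all $t$, where $m=p^j$ and $Z_j\in CH^{m+1}(X\times S)/p$. For $j=0$ this holds with $Z_0=[Z]$. Applying $P^m$ gives $\mu(t)^{pm}=\mathrm{pr}_{X*}(t\cdot Z_{j+1})$, where $Z_{j+1}$ is the component of $P(Z_j)\,w(-T_S)$ of codimension $pm+1$. We take for $Q_j$ the action of the correspondence $Z_j$ on de Rham cohomology. ∎

### 6.3. Non-degeneration

**Theorem 6.4.** *Let $S$ be supersingular of Artin invariant $\sigma$. Then $\iota(u^{p^\sigma})=0$. Consequently, the Hodge–de Rham spectral sequence of $S^{[n]}$ does not degenerate at $E_1$ for $n\ge p^\sigma$.*

*Proof.* We use the linear algebra of Ogus's characteristic subspaces [Og]. Let $\mathbf H=H^2_{\rm crys}(S/W)$ and $\mathbf N=NS(S)\otimes W$. Since $\mathbf H$ is unimodular, $\mathbf N\subset\mathbf H\subset\mathbf N^\vee$, and both inclusions have colength $\sigma$. Moreover $p\mathbf N^\vee\subset\mathbf N$.

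Put $V=\mathbf N/p\mathbf N=NS(S)\otimes k$ and $f=1\otimes\mathrm{Frob}$. Let $c\colon V\to H^2_{\rm dR}(S)$ be the Chern class map. Its kernel $K=p\mathbf H/p\mathbf N$ has dimension $\sigma$. It lies in the $f$-stable subspace $p\mathbf N^\vee/p\mathbf N$, which has dimension $2\sigma$.

The subspaces $K_j=K+fK+\dots+f^jK$ increase strictly until they become $f$-stable. Hence $K_\sigma$ is $f$-stable, and
$$f^{\sigma+1}K\subset K_\sigma .\tag{6.1}$$

Define $k$-linear maps $c_j\colon V\to H^{2p^j}_{\rm dR}(X)$ by $c_j(t\otimes1)=\mu(t)^{p^j}$. Then
$$c_{j+1}(fv)=c_j(v)^p .$$
Lemma 6.3 says that $c_j=Q_j\circ c$, so $c_j(K)=0$ for all $j$. These two facts give $c_j(f^iK)=0$ for $i\le j$. In particular,
$$c_\sigma(K_\sigma)=0 .\tag{6.2}$$

Lift $y$ to $\mathbf y\in\mathbf H$, and let $v\in K$ be the class of $p\mathbf y\in\mathbf N$. On $\mathbf N$ we have $\varphi=p\,(1\otimes\mathrm{Frob})$. So $\varphi(\mathbf y)$ lies in $\mathbf N$ and has class $fv$. By Lemma 6.2, $\iota(u)=\mu(c(fv))=c_0(fv)$. Therefore
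$$\iota(u^{p^\sigma})=c_0(fv)^{p^\sigma}=c_\sigma(f^{\sigma+1}v)=0$$
by (6.1) and (6.2). If $n\ge p^\sigma$, then $u^{p^\sigma}\ne0$ by Lemma 6.1, so $\iota$ is not injective. ∎

## 7. Examples and applications

### 7.1. Hilbert schemes

**Theorem 7.1.** *For a K3 surface $S$ and $n\ge1$, conditions (1)–(4) of (D) are equivalent, and they imply that $H^*_{\rm crys}(S^{[n]}/W)$ is torsion-free.*

*Proof.* The implication (1)⇒(2) is Corollary 4.4.

Assume (2). By Corollary 5.3, the special fibre of the perfect complex $R\Gamma(\mathcal S^{[n]},\Omega^j)$ has cohomology in degrees of a single parity. Its minimal free model over $\mathfrak o$ therefore has zero differentials. So the Hodge numbers of the two fibres agree, and (3) follows from [GS].

Assume (3). Then all Hodge cohomology has even total degree, which gives (4). It also gives $H^{\rm odd}_{\rm dR}(S^{[n]})=0$. By universal coefficients, crystalline cohomology then vanishes in odd degrees and is torsion-free.

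The implication (4)⇒(1) is Theorem 6.4. ∎

Thus $S$ is supersingular exactly when (1.1) fails, and the first failure is at $n=p^{\sigma(S)}$. For $n\ge p^{\sigma(S)}$, the Hodge cohomology of every lift $\mathcal S^{[n]}$ has torsion. The ring $H^*(S^{[n]},\mathcal O)$ does not change: it equals $k[u]/(u^{n+1})$ for all $S$, $n$ and $p$, by Lemma 6.1 and Corollary A.2.

### 7.2. Liftable varieties

Every K3 surface lifts to a smooth formal scheme over $W$ [De], hence so do its Hilbert schemes. K3 surfaces with $\sigma=1$ exist in every characteristic. For such a surface, $S^{[p]}$ is a $W$-liftable variety of dimension $2p$ with trivial canonical bundle whose Hodge–de Rham spectral sequence does not degenerate.

**Example 7.2.** Let $\mathcal S$ be the quartic $x_0^4+x_1^4+x_2^4+x_3^4=0$ over $\mathbb Z[1/2]$. Its reduction is ordinary for $p\equiv1\pmod4$, and is supersingular with $\sigma=1$ for $p\equiv3\pmod4$ [Sh]. So the smooth projective $\mathbb Z[1/2]$-scheme $\mathcal S^{[n]}$ violates Hodge–de Rham degeneration exactly at the primes $p\le n$ with $p\equiv3\pmod4$.

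### 7.3. Moduli of sheaves

**Corollary 7.3.** *Let $X$ be a smooth projective fine moduli space of stable sheaves on a K3 surface $S$. Assume that $S$, $X$ and a universal sheaf are the good reduction of such data in characteristic zero. If $\dim X<p^{\sigma(S)}$, for instance if $S$ has finite height, then $X$ has the Hodge numbers of its lift, its Hodge–de Rham spectral sequence degenerates, and its crystalline cohomology is torsion-free.*

*Proof.* By Corollary 4.4, Theorem 5.2(a) and (5.2), the class of the diagonal is even. Now argue as in Corollary 5.3 and Theorem 7.1. ∎

## Appendix A. The structure sheaf

The following is proved for $p>n$ in [KT]. We use the Frobenius splitting constructed there, but avoid averaging over $\mathfrak S_n$.

**Proposition A.1.** *For a smooth quasi-projective surface $S$, the Hilbert–Chow morphism $h$ satisfies $Rh_*\mathcal O_{S^{[n]}}=\mathcal O_{S^{(n)}}$.*

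*Proof.* Since $S^{(n)}$ is normal, $h_*\mathcal O=\mathcal O$. Near a cycle $\sum n_ix_i$, the map $h$ is étale locally a product of the Hilbert–Chow morphisms for $n_i$ points on $\mathbb A^2$. So let $X=(\mathbb A^2)^{[n]}$ and $M=H^i(X,\mathcal O)$ with $i>0$. By induction on $n$, we may assume that the finitely generated $\mathcal O((\mathbb A^2)^{(n)})$-module $M$ is supported on the small diagonal.

The translation group $T=\mathbb G_a^2$ acts on $M$. We also let $\mathbb G_m$ act on $\mathbb A^2$ with generic positive weights. It normalizes $T$.

*Step 1: $M^T$ is finite-dimensional.* Filter $M$ by powers of the ideal of the reduced small diagonal. There are finitely many subquotients, and each is a $T$-equivariant coherent sheaf on a single reduced $T$-orbit. Such a sheaf is locally free, and an invariant section is determined by its value at one point.

*Step 2: Frobenius is injective on $M$.* Let $\mathrm{vol}$ be the form of Lemma 2.4, and let $g=\prod_ix_iy_i$. The section $g^{p-1}\mathrm{vol}^{1-p}$ of $\omega_X^{1-p}$ defines a map $\mathrm{Fr}_*\mathcal O_X\to\mathcal O_X$. Over the locus of distinct points it pulls back to the standard splitting of $\mathbb A^{2n}$. So it sends $1$ to $1$, and $X$ is Frobenius split.

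*Step 3: $M$ has no vectors of weight zero.* The group $\mathbb G_m$ has finitely many fixed points on $X$, and all limits at $0$ exist. The Białynicki-Birula decomposition filters $X$ by affine spaces $C$. For a cell of codimension $r$ with normal bundle $\mathcal N$, the local cohomology of $\mathcal O$ along $C$ lies in degree $r$. It has an exhaustive filtration with subquotients $H^0(C,\det\mathcal N\otimes\Gamma^m\mathcal N)$.

Functions on $C$ have weights $\le0$, and the fibre of $\mathcal N$ at the fixed point has weights $<0$. So cells with $r>0$ contribute only negative weights. The open cell has no higher cohomology.

Suppose now that $M\neq0$. Then $M^T\ne0$, because $T$ is unipotent. Frobenius preserves $M^T$, is injective on it, and multiplies weights by $p$. By Step 1, all weights of $M^T$ must be zero. This contradicts Step 3. ∎

**Corollary A.2.** *For a K3 surface $S$, we have $R\Gamma(S^{[n]},\mathcal O)\simeq\bigoplus_{j=0}^nk[-2j]$.*

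*Proof.* By Proposition A.1 and Lemma 2.2, the left-hand side is
$$L\Gamma^n(R\Gamma(S,\mathcal O))=L\Gamma^n(k\oplus k[-2])=\bigoplus_{j=0}^nL\Gamma^j(k[-2]).$$
Now apply (2.2). ∎
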